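# Which decaying perturbations preserve absolutely continuous spectrum? The Kiselev–Last–Simon conjecture and two sharp thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kiselev, Last and Simon conjectured that an $\ell^2$ perturbation preserves the absolutely continuous (a.c.) spectrum of every one-dimensional discrete Schrödinger operator. We disprove this: there is a limit-periodic operator whose a.c. spectrum is destroyed by every potential $\lambda n^{-\gamma}$ with $\lambda\neq0$ and $0<\gamma<1$. We then prove sharp replacements for the conjecture. Perturbations of size $O(1/n)$ preserve the a.c. spectrum of every Jacobi matrix, and no larger monotone bound does. Hilbert–Schmidt perturbations preserve it for reflectionless backgrounds whose gap lengths lie in $\ell^{2/3}$, and the exponent $2/3$ is optimal. They also preserve it for all analytic one-frequency quasi-periodic Schrödinger operators.

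## 1. Introduction

A Jacobi matrix acts on $\ell^2(\mathbb N)$ or $\ell^2(\mathbb Z)$ by
$$(Ju)_n=a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1}.$$
We always assume $a_n>0$, $b_n\in\mathbb R$ and $\sup_n(a_n+a_n^{-1}+|b_n|)<\infty$. The restriction of a two-sided $J$ to $\mathbb N=\{1,2,\dots\}$ is $J^+$. The two-sided operator with $a\equiv1$ and $b=W$ is $H_W$.

For a half-line $J$, let $\mu$ be the spectral measure of $\delta_1$ and $m(z)=\int(t-z)^{-1}d\mu(t)$. The essential support of the a.c. spectrum is
$$\Sigma_{ac}(J)=\{x:0<\operatorname{Im}m(x+i0)<\infty\}.$$
Relations between such sets are understood up to Lebesgue null sets.

Kozhan [Ko1] characterized exponentially decaying perturbations of periodic Jacobi matrices through $m$, using the "magic formula" of [DKS]. He pointed out that almost periodic backgrounds need another method, and later treated finite-range perturbations of finite gap matrices [Ko2]. The general question is how the decay of a perturbation affects the spectral measure when the background is not periodic. We study it for slowly decaying perturbations, where the basic invariant is $\Sigma_{ac}$ rather than a meromorphic continuation.

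### Previous results

* For arbitrary backgrounds, trace class perturbations preserve $\Sigma_{ac}$ (Kato–Rosenblum). We know of no weaker decay condition that was shown to suffice. Last [La] showed that decay together with bounded variation does not suffice.
* $\ell^2$ perturbations preserve $\Sigma_{ac}$ for the free background (Deift–Killip [DK], Killip–Simon [KS]), periodic backgrounds (Killip [Ki], Damanik–Killip–Simon [DKS]) and finite gap backgrounds (Yuditskii [Yu]).
* For other backgrounds, there are conditional criteria for power decay (Christ–Kiselev [CK]) and results for random perturbations (Breuer–Last [BL]). For almost reducible quasi-periodic backgrounds, Damanik–Li–You–Zhou [DLYZ] showed that the essential spectrum stays purely a.c. if $\sum|n||V_n|<\infty$.

The central conjecture, in the form stated in [BL], is the following.

**Conjecture (Kiselev–Last–Simon [KLS]).** For every background $W$ and every $V\in\ell^2$, one has $\Sigma_{ac}(H_W^++V)=\Sigma_{ac}(H_W^+)$.

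### New results

**Theorem A (the conjecture is false).** For every $\varepsilon>0$ there is a limit-periodic $W$ with $\|W\|_\infty<\varepsilon$ such that $H_W$ has purely a.c. spectrum and $|\Sigma_{ac}(H_W^+)|>0$, but $H_W^++\lambda n^{-\gamma}$ has no a.c. spectrum for any real $\lambda\ne0$ and any $0<\gamma<1$.

**Theorem B (the universal threshold is $1/n$).**

(i) If two half-line Jacobi matrices satisfy $|\tilde a_n-a_n|+|\tilde b_n-b_n|=O(1/n)$, then $\Sigma_{ac}(\tilde J)=\Sigma_{ac}(J)$.

(ii) Let $v_n>0$ be nonincreasing with $\sup nv_n=\infty$. Then there are a limit-periodic $W$ and $V\in\ell^2$ with $0\le V_n\le v_n$ such that $|\Sigma_{ac}(H_W^+)|>0$ and $H_W^++V$ has no a.c. spectrum.

The gaps $G_j$ of a compact set $E\subset\mathbb R$ are the bounded components of its complement. The standard notion of a reflectionless matrix is recalled in Section 5.

**Theorem C (sharp infinite gap theorem).**

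(i) Let $J$ be two-sided and reflectionless on $E=\sigma(J)$, and suppose $\sum_j|G_j|^{2/3}<\infty$. Then $\Sigma_{ac}(\tilde J)=E$ for every Jacobi matrix $\tilde J$ with $\tilde J-J^+$ Hilbert–Schmidt.

(ii) For every $s>2/3$ there are a homogeneous compact set $E$ with $\sum_j|G_j|^s<\infty$ and a number $\gamma>1/2$ such that $J^++n^{-\gamma}$ has no a.c. spectrum whenever $\sigma(J)=E$.

In (ii), reflectionless matrices with spectrum $E$ exist by [SY]. They are almost periodic and satisfy $\Sigma_{ac}(J^+)=E$.

**Theorem D (quasi-periodic backgrounds).** Let $W_n=w(\theta+n\alpha)$, where $w:\mathbb R/\mathbb Z\to\mathbb R$ is analytic, $\alpha$ is any irrational number and $\theta$ is any phase. Then $\Sigma_{ac}(\tilde J)=\Sigma_{ac}(H_W^+)$ for every Jacobi matrix $\tilde J$ with $\tilde J-H_W^+$ Hilbert–Schmidt.

In particular, the conjecture holds for the almost Mathieu operator.

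One ingredient is of independent interest. Define the transfer matrices
$$A_n(z)=\frac1{a_n}\begin{pmatrix}z-b_n&-1\\a_n^2&0\end{pmatrix},\qquad T_0=1,\qquad T_n=A_n\cdots A_1=\begin{pmatrix}p_n&-q_n\\a_np_{n-1}&-a_nq_{n-1}\end{pmatrix}.$$
Here $\det T_n=1$, the $p_n$ are the orthonormal polynomials of $\mu$, and the $a_1q_{n+1}$ are those of the once-stripped matrix.

**Theorem E.** For every half-line Jacobi matrix and a.e. $x\in\Sigma_{ac}(J)$,
$$\sup_{N\ge1}\frac1N\sum_{n=0}^N\|T_n(x)\|^2<\infty. \tag{1.1}$$

Last and Simon [LS] proved this with $\liminf$ in place of $\sup$. The supremum bound was known under a Szegő condition [MNT] and for ergodic matrices [ALS]. Without averaging it is false [Av].

### Conventions

We write $y=\operatorname{Im}z$ and $\Gamma(x)=\{z:|\operatorname{Re}z-x|<y\}$. "Near $x$" means for all $z\in\Gamma(x)$ with $y$ sufficiently small. Constants $c,C>0$ may depend on the operators and on $x$.

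We use Plessner's theorem [GM, Ch. VI]:

**(P)** If $f$ is holomorphic in $\mathbb C_+$, then for a.e. $x$ either $f$ has a finite nontangential limit at $x$, or $f(\Gamma(x)\cap\{y<\eta\})$ is dense in $\mathbb C$ for every $\eta>0$.

## 2. Proof of Theorem E

Stripping does not change $\Sigma_{ac}$. So it suffices to prove, for a.e. $x\in\Sigma_{ac}$, that
$$\sum_{j<n}p_j(x)^2=\max_{\deg P<n}\frac{|P(x)|^2}{\int|P|^2d\mu}=O(n).$$
The compact sets
$$F_\delta=\{x:\mu([x-r,x+r])\ge\delta r\text{ for }0<r\le1\}$$
cover almost all of $\Sigma_{ac}$ as $\delta\downarrow0$. Fix $F=F_\delta$ with $|F|>0$, and fix $A>\max(1,1/|F|)$.

We use Rakhmanov's constrained equilibrium problem [Ra]. Among probability densities $0\le f\le A1_F$, choose one minimizing
$$-\iint\log|s-t|\,f(s)f(t)\,ds\,dt.$$
A minimizer exists because this set of densities is weakly compact in $L^2(F)$ and the kernel is square integrable.

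The potential $U(z)=\int\log|z-t|f(t)\,dt$ is continuous on $\mathbb C$. Moving mass from $\{f>0\}$ to $F\cap\{f<A\}$ shows that
$$\operatorname*{ess\,sup}_{F\cap\{f<A\}}U\le\operatorname*{ess\,inf}_{\{f>0\}}U.$$
Subtract the constant on the right from $U$. By continuity and the minimum principle, $U\ge0$ on $\mathbb C$. Hence $U=0$ a.e. on $F\cap\{f<A\}$, and
$$|F\cap\{U\ne0\}|\le1/A. \tag{2.1}$$

Let $P\neq0$ have degree less than $n$. The function $\log|P|-nU$ is subharmonic off $F$ and tends to $-\infty$ at infinity. So $|P|e^{-nU}$ attains its maximum at some $x_*\in F$. Normalize this maximum to be $1$, and put $r=1/(An)$.

We claim there is a complex affine function $\ell$ with
$$|nU-\operatorname{Re}\ell|\le C_0\quad\text{on }\{|z-x_*|\le r\},$$
where $C_0$ is absolute. Indeed, the part of the integral with $|t-x_*|\le2r$ is a constant plus $O(Ar)$. On the remaining part,
$$\log|z-t|=\log|x_*-t|+\operatorname{Re}\frac{z-x_*}{x_*-t}+O\Big(\frac{r^2}{|x_*-t|^2}\Big),$$
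and the error integrates to $O(Ar)$.

The holomorphic function $Pe^{-\ell}$ is therefore bounded by $e^{C_0}$ on this disc and has modulus at least $e^{-C_0}$ at its center. By Cauchy's estimate, for an absolute $c_0\in(0,1)$,
$$|P|\ge|P|e^{-nU}\ge\tfrac12e^{-2C_0}\quad\text{on }\{|z-x_*|\le c_0r\}.$$
Since $x_*\in F$, we get $\int|P|^2d\mu\ge c\delta/(An)$.

If $U(x)=0$, then $|P(x)|\le1$. Thus $\sum_{j<n}p_j(x)^2\le CAn/\delta$ for all $n$. Using (2.1) and letting $A\to\infty$ finishes the proof. ∎

## 3. The counterexamples

A slowly decaying potential can hold the local energy $x-V_n$ inside a gap of the background for a long time. Slowly varying potentials that move gaps were also used in [La, LL].

**Lemma 3.1.** Let $J$ be two-sided, let $V$ be real and bounded, and let $I\subset[2,N]$ be an integer interval with $|I|\ge8$. Suppose that for some $t\in\mathbb R$ and $0<\kappa\le1$,
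$$\operatorname{dist}(x-t,\sigma(J))\ge2\kappa,\qquad|V-t|\le\kappa\text{ on }I.$$
Then the transfer matrices of $J^++V$ satisfy
$$\sum_{n=0}^N\|T_n(x)\|^2\ge c|I|e^{c\kappa|I|},$$
where $c$ depends only on $J$.

*Proof.* This is a Combes–Thomas estimate. For $\varphi$ supported in $I$ we have $\|(J^++V-x)\varphi\|\ge\kappa\|\varphi\|$.

Put $d(n)=\operatorname{dist}(n,\mathbb Z\setminus I)$, $\eta=\kappa/(8\max(1,\|a\|_\infty))$ and $\chi=e^{\eta d}-1$. Let $I'$ be $I$ enlarged by one site at each end. For any solution $u$ of the perturbed recurrence at energy $x$,
$$\kappa\|\chi u\|\le\|[J,\chi]u\|\le4\eta\|a\|_\infty\|e^{\eta d}1_{I'}u\|.$$
Since $e^{\eta d}1_{I'}=\chi+1_{I'}$, this gives $\|e^{\eta d}1_{I'}u\|\le2\|1_{I'}u\|$.

Apply this to $u_n=p_{n-1}(x)$ and $u_n=q_{n-1}(x)$. With $S_n=p_{n-1}^2+q_{n-1}^2\le\|T_{n-1}\|^2$, we obtain
$$\sum_{I'}e^{2\eta d(n)}S_n\le4\sum_{I'}S_n.$$
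The identity $\det T_n=1$ gives $S_n+S_{n+1}\ge2/a_n$. Also $d\ge|I|/4$ on at least $|I|/2$ consecutive sites. The lemma follows. ∎

**Corollary 3.2.** Let $\lambda\neq0$, $0<\gamma<1$ and $2b<1+1/\gamma$. Suppose that for a.e. $x\in\sigma(J)$ there are $t_k\to0$, of the same sign as $\lambda$, with
$$\operatorname{dist}(x-t_k,\sigma(J))\ge c|t_k|^b.$$
Then $J^++\lambda n^{-\gamma}$ has no a.c. spectrum.

*Proof.* Let $2\kappa$ be this distance. Since $x\in\sigma(J)$, we have $\kappa\le|t_k|/2$. The interval $I=\{n:|\lambda n^{-\gamma}-t_k|\le\kappa\}$ satisfies
$$\max I\le C|t_k|^{-1/\gamma},\qquad |I|\ge c\kappa|t_k|^{-1-1/\gamma}-1.$$
So $\kappa|I|\ge c|t_k|^{2b-1-1/\gamma}$ for large $k$, and the exponent is negative. By Lemma 3.1, (1.1) fails for the perturbed operator at $x$. Its a.c. spectrum lies in $\sigma(J)$ by Weyl's theorem, so Theorem E finishes the proof. ∎

### Proof of Theorem C(ii)

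Choose $0<\beta<1/2$ with $s(1+\beta)>1$, and then $1/2<\gamma<1/(1+2\beta)$. Start with $[0,1]$. At step $k\ge1$, remove from each remaining interval its open middle part of relative length $2^{-\beta k}$. Let $E$ be the resulting set.

The intervals at step $k$ have length $\asymp2^{-k}$, and $E$ fills at least a fixed proportion of each. So $E$ is homogeneous. Step $k$ creates $2^{k-1}$ gaps of length $\asymp2^{-(1+\beta)k}$, so $\sum|G_j|^s<\infty$.

All but countably many $x\in E$ lie, for infinitely many $k$, to the right of the gap removed from their interval at step $k$. Write the center of that gap as $x-t_k$. Then $0<t_k\le C2^{-k}$ and $\operatorname{dist}(x-t_k,E)\ge ct_k^{1+\beta}$. Apply Corollary 3.2 with $b=1+\beta$. ∎

### The limit-periodic construction

We use periodic approximation in the manner of Avron–Simon [AS]. The point is that the size of each correction is fixed *before* its period is chosen.

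Let $\nu_W$ be the sum of the spectral measures of $H_W$ for $\delta_0$ and $\delta_1$. It has mass $2$, and $H_W$ is purely a.c. if $\nu_W$ is.

**Lemma 3.3.** Let $W$ be $p$-periodic and let $\tau>0$. There are $h\in(0,\tau)$, $\epsilon\in(0,1)$ and $S\subset\sigma(H_W)$ with $|\sigma(H_W)\setminus S|<\tau$ such that, for all large integers $\ell$, the potential $W'=W+h1_{\ell p\mathbb Z}$ satisfies:

(a) $\|\nu_{W'}-\nu_W\|\le\tau$ in total variation.

(b) For each $x\in S$ and each sign, there is $t$ with $1/\ell\le\pm t\le1/(\epsilon\ell)$ and $\operatorname{dist}(x-t,\sigma(H_{W'}))\ge\epsilon/\ell$.

*Proof.* Let $T=T_p(x)$. We use standard Floquet theory [Si, Ch. 5]. The spectrum is $\{|\operatorname{tr}T|\le2\}$, and $\nu_W$ is a.c. Where $|\operatorname{tr}T|<2$, we can write $\operatorname{tr}T=2\cos\vartheta$ with $\vartheta\in(0,\pi)$ smooth and $\vartheta'\ne0$. There the density of $\nu_W$ is
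$$\frac{1+|\zeta|^2}{2\pi\operatorname{Im}\zeta},$$
where $\zeta\in\mathbb C_+$ is the fixed point of the Möbius map $T$.

Put $R=(T-\cos\vartheta)/\sin\vartheta$. This matrix is real and $R^2=-1$, so $R_{21}\neq0$. The monodromy of $W'$ is
$$T'=\begin{pmatrix}1&-h\\0&1\end{pmatrix}(\cos\ell\vartheta+R\sin\ell\vartheta).$$

Choose a finite union $S'$ of compact intervals in $\{|\operatorname{tr}T|<2\}$ with $\nu_W(\mathbb R\setminus S')<\tau/8$ and $|\sigma(H_W)\setminus S'|<\tau/2$. The set $\{\vartheta\in[0,\pi]:|\sin\ell\vartheta|<\eta\}$ has measure at most $\pi\eta$. We can therefore fix $\eta>0$ such that
$$\nu_W\{x\in S':|\sin\ell\vartheta(x)|<\eta\}<\tau/8\quad\text{for all }\ell\geq1.$$

The matrices $\cos\phi+R(x)\sin\phi$, with $x\in S'$ and $|\sin\phi|\ge\eta$, form a compact set of elliptic matrices. Each fixes $\zeta(x)$. Fix a small $h\in(0,\tau)$, independent of $\ell$. Then on $S'\cap\{|\sin\ell\vartheta|\ge\eta\}$ the matrix $T'$ is elliptic, and the density of $\nu_{W'}$ is at least $1-\tau/8$ times that of $\nu_W$. So $(\nu_W-\nu_{W'})_+$ has mass at most $\tau/2$. The two measures have equal mass, which proves (a).

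On $S'$ we have
$$\operatorname{tr}T'=2\cos\ell\vartheta-hR_{21}\sin\ell\vartheta=\sqrt{4+h^2R_{21}^2}\,\cos(\ell\vartheta+\varphi),$$
with $\varphi$ smooth and independent of $\ell$. The amplitude is at least $2+c$. For large $\ell$, the phase has derivative of modulus $\asymp\ell$. Hence every subinterval of $S'$ of length $C/\ell$ contains an interval of length $c/\ell$ on which $|\operatorname{tr}T'|>2$. To obtain (b), take for $S$ a sufficiently large compact subset of the interior of $S'$, and take $\epsilon$ small. ∎

Start with $W_1=0$, of period $p_1=1$. Given $W_k$ of period $p_k$, apply the lemma with a number $\tau_k$ to obtain $h_k,\epsilon_k,S_k$. Choose a sufficiently large $\ell_k$, to be specified below, and let $W_{k+1}=W_k'$. Put $\kappa_k=\epsilon_k/(4\ell_k)$. We choose the $\tau_k$ so that
$$\tau_1<\varepsilon/2,\qquad\tau_k\le2^{-k}/p_k,\qquad\tau_{k+1}\le\min(\tau_k/2,\kappa_k).$$

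The limit $W$ is even and limit-periodic, and $\|W-W_k\|_\infty\le2\tau_k$. The measures $\nu_{W_k}$ converge weakly to $\nu_W$ and are Cauchy in total variation by (a). So $H_W$ is purely a.c. Decoupling at $0$ and using evenness gives $|\Sigma_{ac}(H_W^+)|>0$.

Since $\sigma(H_{W_k})$ has at most $p_k$ components,
$$|\sigma(H_W)\setminus S_k|\le4p_k\tau_k+\tau_k\le5\cdot2^{-k}.$$
By Borel–Cantelli and (b), for a.e. $x\in\sigma(H_W)$, all large $k$ and each sign, there is $t_k$ with
$$\frac1{\ell_k}\le\pm t_k\le\frac1{\epsilon_k\ell_k},\qquad\operatorname{dist}(x-t_k,\sigma(H_W))\ge2\kappa_k. \tag{3.1}$$

**Proof of Theorem A.** Choose $\ell_k\ge(2/\epsilon_k)^k$. Then $|t_k|\le\ell_k^{-1+1/k}\to0$ and $\kappa_k\ge\frac14\ell_k^{-1-1/k}$. For every $b>1$, it follows that $\kappa_k\ge|t_k|^b$ for large $k$. So Corollary 3.2 applies for all $\lambda\neq0$ and $0<\gamma<1$. ∎

**Proof of Theorem B(ii).** Replace $v_n$ by $\min(v_n,n^{-2/3})$. This preserves the hypotheses and ensures $v\in\ell^2$. Once $\epsilon_k$ is known, choose $N_k>2N_{k-1}$ such that $N_kv_{N_k}\ge k\epsilon_k^{-6}$ and such that
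$$\ell_k=\lceil2/(\epsilon_kv_{N_k})\rceil$$
is large enough for Lemma 3.3. Define
$$V_n=\frac2{\epsilon_k\ell_k}\Big(\frac{2n}{N_k}-1\Big)\quad\text{for }N_k/2<n\le N_k,$$
and $V_n=0$ elsewhere. Then $0\le V_n\le v_n$.

Take $t_k>0$ in (3.1), and let $I=\{n\in(N_k/2,N_k]:|V_n-t_k|\le\kappa_k\}$. For large $k$ we have $|I|\ge\epsilon_k^2N_k/16\geq 8$ and $\kappa_k\ge\epsilon_k^2v_{N_k}/16$. Lemma 3.1 gives
$$\frac1{N_k}\sum_{n\le N_k}\|T_n(x)\|^2\ge\frac{c\kappa_k|I|^2}{N_k}\ge c\epsilon_k^6N_kv_{N_k}\ge ck.$$
Conclude by Weyl's theorem and Theorem E. ∎

## 4. Proof of Theorem B(i)

By symmetry it suffices to prove $\Sigma_{ac}(J)\subset\Sigma_{ac}(\tilde J)$. Put $K=\tilde J-J$. After a finite rank change of $\tilde J$, we may assume $|\tilde a_n-a_n|\le a_n/2$. Then $J\pm K$ are both Jacobi matrices. Let $m_\pm$ be their $m$-functions.

Put $G=(J-z)^{-1}$. Since $K$ is Hilbert–Schmidt,
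$$f(z)=\det\big(1-(KG)^2\big)$$
is holomorphic in $\mathbb C_+$. Perturbation determinants are the basic tool of [Ki, KS]. The pairing of opposite perturbations appears, for another purpose, in [DHKS].

Fix $x$ such that (1.1) holds for $J$, the functions $m$ and $m_\pm$ have finite nontangential limits at $x$, and $\operatorname{Im}m(x+i0)>0$. By Theorem E, almost every $x\in\Sigma_{ac}(J)$ qualifies. We shall prove that
$$|f(z)|^2\operatorname{Im}m_+(z)\operatorname{Im}m_-(z)\ge c\quad\text{near }x. \tag{4.1}$$

This suffices. Since $m_\pm$ are bounded near $x$, (4.1) shows that $f$ is bounded away from zero there. By (P), $f$ has a finite nontangential limit at almost every such $x$. Then (4.1) forces $\operatorname{Im}m_+(x+i0)>0$.

**Step 1: complex energies.** As in [ALS], write $T_n(x)^{-1}T_n(z)$ as the ordered product of the factors
$$1+T_j(x)^{-1}(A_j(z)-A_j(x))T_{j-1}(x).$$
Since $\|T_j^{-1}\|=\|T_j\|$, (1.1) gives
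$$\|T_n(z)\|\le\|T_n(x)\|e^{Cn|z-x|}. \tag{4.2}$$

**Step 2: a density of states bound.** We claim that
$$\sum_{n\le L}\operatorname{Im}G_{nn}(z)\le C(L+1/y)\qquad(z\in\Gamma(x),\ L\ge1). \tag{4.3}$$

We may assume $L\ge3$. Let $P$ be an entry of $T_L$ with $|P(x)|\ge\|T_L(x)\|/2$. It is a constant multiple of the characteristic polynomial of a restriction $J_I$, where $I$ is one of $[1,L]$, $[1,L-1]$, $[2,L]$, $[2,L-1]$. If $\lambda_j$ are its zeros, (4.2) gives
$$\sum_j\frac{y^2}{(x-\lambda_j)^2+y^2}\le\sum_j\log\Big(1+\frac{y^2}{(x-\lambda_j)^2}\Big)=2\log\Big|\frac{P(x+iy)}{P(x)}\Big|\le C(1+Ly).$$
Thus $\operatorname{Im}\operatorname{tr}(J_I-z)^{-1}\le C(L+1/y)$ in $\Gamma(x)$.

Decoupling $I$ from its complement changes $G$ by an operator of rank at most $4$ and norm at most $2/y$. The sites of $[1,L]\setminus I$ contribute at most $2/y$. This proves (4.3).

**Step 3: splitting the perturbation.** Let $\psi=G\delta_1$. Then $y\|\psi\|^2=\operatorname{Im}m$ and $|\psi_n|\le(1+|m|)\|T_{n-1}(z)\|$.

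Put $N=\lceil\eta/y\rceil$, where $0<\eta\le1$. By (1.1) and (4.2), we have $y\sum_{n<N}|\psi_n|^2\le C\eta$ near $x$, with $C$ independent of $\eta$. Fix $\eta$ so small that
$$y\|Q\psi\|^2\ge c\quad\text{near }x,\qquad Q=1_{[N,\infty)}. \tag{4.4}$$

Let $K'=1_{[1,N]}K1_{[1,N]}$ and $K''=K-K'$. Then $K''=QK''Q$ and $\|K''\|\le C/N\le Cy$. Put
$$G_\pm=(J\pm K''-z)^{-1},\qquad B=K''G,\qquad d_\pm=\det(1\pm K'G_\pm).$$
The factorization $1\pm KG=(1\pm K'G_\pm)(1\pm B)$ and the invariance of determinants under conjugation give
$$f=d_+d_-\det(1-B^2). \tag{4.5}$$

**Step 4: the tail.** We have $\|G^*\delta_n\|^2=\operatorname{Im}G_{nn}/y$. Summing (4.3) over dyadic blocks gives
$$\|B\|_{HS}^2\le\frac Cy\sum_{n\ge N}\frac{\operatorname{Im}G_{nn}}{n^2}\le C\Big(\frac1{Ny}+\frac1{(Ny)^2}\Big)\le C.$$
The inverses $(1\pm B)^{-1}=1\mp K''G_\pm$ have norm at most $C$. Therefore
$$|\det(1-B^2)|^{-1}=\big|\det\big(1+B^2(1-B^2)^{-1}\big)\big|\le e^{C\|B\|_{HS}^2}\le C. \tag{4.6}$$

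**Step 5: the head.** Fix a sign. Let $u=(J\pm K-z)^{-1}\delta_1$ and $u'=G_\pm\delta_1$.

For any Jacobi matrix truncated to $[1,L]$, Cramer's rule gives the $(n,1)$ entry of the resolvent as
$$(-1)^{n-1}a_1\cdots a_{n-1}\frac{\det(J_{[n+1,L]}-z)}{\det(J_{[1,L]}-z)}.$$
Apply this to $J\pm K$ and $J\pm K''$, and let $L\to\infty$. For $n\ge N$ we obtain
$$u_n=\frac{\pi_\pm}{d_\pm}u_n',\qquad\pi_\pm=\prod_{j<N}\Big(1\pm\frac{\tilde a_j-a_j}{a_j}\Big).$$

The resolvent identity $\psi=u'\pm GK''u'$ gives $\|Q\psi\|\le C\|Qu'\|$. By (4.4),
$$\operatorname{Im}m_\pm=y\|u\|^2\ge c\,\pi_\pm^2/|d_\pm|^2.$$
Finally, $\pi_+\pi_-\ge c$, because the ratios $(\tilde a_j-a_j)/a_j$ are square summable and at most $1/2$ in modulus. Multiplying the two inequalities and using (4.5) and (4.6) proves (4.1). ∎

## 5. A criterion for Hilbert–Schmidt stability

Let $J$ be two-sided. For $z\in\mathbb C_+$, let $u^\pm$ be the solutions of $Ju=zu$ that are square summable at $\pm\infty$. Put
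$$M_n=a_{n-1}u^+_{n-1}/u^+_n,\qquad\Lambda_n=a_{n-1}u^-_{n-1}/u^-_n.$$
The functions $M_n$ and $-\Lambda_n$ map $\mathbb C_+$ holomorphically into itself, and $-1/M_n$ is the $m$-function of $J|_{[n,\infty)}$. Both $M_n$ and $\Lambda_n$ satisfy
$$w_n=z-b_n-a_n^2/w_{n+1}. \tag{5.1}$$
It follows that, for $z$ in a compact subset of $\mathbb C_+$, the values $M_n$ and $-\Lambda_n$ stay in a compact subset of $\mathbb C_+$ independent of $n$.

The matrix $J$ is *reflectionless* on $E$ if $M_n(t+i0)=\overline{\Lambda_n(t+i0)}$ for a.e. $t\in E$. By (5.1), this condition does not depend on $n$.

**Definition.** A point $x\in\mathbb R$ is *transparent* if there are a compact set $\mathcal K\subset\mathbb C_+$ and a constant $C$ such that, near $x$ and uniformly in $n\ge1$,
$$M_n(z)\in\mathcal K,\qquad\big|\Lambda_n(z)-\overline{M_n(z)}\big|\le C\sqrt y.$$

**Proposition 5.1.** If $\tilde J$ is a Jacobi matrix with $\tilde J-J^+$ Hilbert–Schmidt, then almost every transparent point of $J$ belongs to $\Sigma_{ac}(\tilde J)$.

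*Proof.* We use the hyperbolic contraction in (5.1), an idea familiar from [BP, Re]. For $w,w'\in\mathbb C_+$, define
$$s(w,w')=\frac{|w-w'|}{2\sqrt{\operatorname{Im}w\operatorname{Im}w'}},\qquad\rho(w,w')=\frac{|w-w'|}{|w-\overline{w'}|}=\frac s{\sqrt{1+s^2}},$$
$$\mathcal B(w,w')=\log(1+s^2)=\log\frac{|w-\overline{w'}|^2}{4\operatorname{Im}w\operatorname{Im}w'}.$$
All three are invariant under $SL(2,\mathbb R)$.

**Step 1: separating the perturbation from the free evolution.** Let $-1/\tilde M_n$ be the $m$-function of $\tilde J|_{[n,\infty)}$. Set $\tilde a_0=a_0$ and
$$k_n=|\tilde a_{n-1}-a_{n-1}|+|\tilde b_n-b_n|,\qquad\Phi_n(w)=(a_{n-1}/\tilde a_{n-1})^2(w+b_n-\tilde b_n).$$
Define
$$Y_n=\tilde M_n+\tilde b_n-b_n,\qquad X_n=\Phi_n(Y_n),\qquad\rho_n=\rho(Y_n,M_n).$$
Then $X_1=\tilde M_1$ and $Y_n=z-b_n-a_n^2/X_{n+1}$.

The map in (5.1) is a real Möbius map followed by translation by $iy$. Hence
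$$s(X_{n+1},M_{n+1})^2=s(Y_n-iy,M_n-iy)^2\ge\Big(1+\frac y{\operatorname{Im}M_n}\Big)s(Y_n,M_n)^2. \tag{5.2}$$

On a compact set of $z$, all of $X_n,Y_n,M_n$ lie in a compact subset of $\mathbb C_+$. So (5.2) gives, with some $\vartheta<1$,
$$s(Y_n,M_n)\le\vartheta\big(s(Y_{n+1},M_{n+1})+Ck_{n+1}\big).$$
Iterating,
$$\rho_n\le s(Y_n,M_n)\le C\sum_{j\ge1}\vartheta^jk_{n+j}. \tag{5.3}$$
The right side is square summable in $n$. In particular $\mathcal B_n:=\mathcal B(X_n,M_n)\to0$.

**Step 2: a holomorphic function.** For $w\in\mathbb C_+$ and $\lambda\in\mathbb C_-$, put
$$h_n(w,\lambda)=\log(\Phi_n(w)-\lambda)-\log(w-\lambda),$$
using principal logarithms.

Let $\lambda$ range over a compact subset of $\mathbb C_-$. We have $|\Phi_n(w)-w|\le Ck_n(1+|w|)$, and the segment from $w$ to $\Phi_n(w)$ stays at distance at least $c(1+|w|)$ from $\lambda$. Thus $|h_n(w,\lambda)|\le Ck_n$ for all $w\in\mathbb C_+$.

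Apply Cauchy's estimate in $\lambda$ and Schwarz's lemma in $w$. For
$$D_n(\lambda)=h_n(Y_n,\lambda)-h_n(M_n,\lambda)$$
they give
$$|D_n(\lambda)|\le Ck_n\rho_n,\qquad|D_n(\lambda)-D_n(\lambda')|\le Ck_n\rho_n|\lambda-\lambda'|. \tag{5.4}$$
Here $C$ depends only on the operators and on a convex compact subset of $\mathbb C_-$ containing $\lambda,\lambda'$.

By (5.3) and (5.4), the series
$$F(z)=\sum_{n\ge1}D_n(\Lambda_n)$$
converges locally uniformly. So $F$ is holomorphic in $\mathbb C_+$.

**Step 3: a lower bound.** Work near a transparent point $x$. From (5.2),
$$\mathcal B_{n+1}-\mathcal B(Y_n,M_n)\ge\log\Big(1+\frac{y\rho_n^2}{\operatorname{Im}M_n}\Big)\ge cy\rho_n^2.$$
The definition of $\mathcal B$ gives
$$2\operatorname{Re}h_n(w,\overline{M_n})=\mathcal B(\Phi_n(w),M_n)-\mathcal B(w,M_n)+\log\Phi_n',$$
where $\Phi_n'$ is a positive constant. Consequently
$$\begin{aligned}2\operatorname{Re}D_n(\overline{M_n})&=\mathcal B_n-\mathcal B(Y_n,M_n)-\mathcal B(\Phi_n(M_n),M_n)\\&\ge\mathcal B_n-\mathcal B_{n+1}+cy\rho_n^2-Ck_n^2.\end{aligned}$$

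By (5.4) and transparency, replacing $\overline{M_n}$ by $\Lambda_n$ changes the left side by at most
$$Ck_n\rho_n\sqrt y\le cy\rho_n^2+C'k_n^2.$$
Summing over $n$, we obtain
$$2\operatorname{Re}F(z)\ge\mathcal B(\tilde M_1(z),M_1(z))-C\sum_nk_n^2\quad\text{near }x. \tag{5.5}$$

In particular $\operatorname{Re}F$ is bounded below near $x$. By (P), $F$ has a finite nontangential limit at almost every transparent point. At such a point, (5.5) confines $\tilde M_1(z)$ to a compact subset of $\mathbb C_+$. Since $-1/\tilde M_1$ is the $m$-function of $\tilde J$, the proposition follows. ∎

## 6. Proof of Theorem C(i)

Define a finite measure $\nu$ by placing mass $|G_j|^{2/3}$ at both endpoints of each gap $G_j$. For a.e. $x$ we have $\nu([x-r,x+r])=O(r)$.

Fix such an $x\in E$, different from $\min E$ and $\max E$. Every gap that meets $(x-r,x+r)$ has an endpoint in this interval. Since $\sum g_j\le(\sum g_j^{2/3})^{3/2}$ for $g_j\ge0$, we get
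$$|(x-r,x+r)\setminus E|\le Cr^{3/2}$$
for small $r$, and hence for all $r>0$. A dyadic decomposition then gives
$$\omega(z):=\frac1\pi\int_{\mathbb R\setminus E}\frac{y\,dt}{|t-z|^2}\le C\sqrt y\qquad(z\in\Gamma(x)).$$
We show that $x$ is transparent.

For $g\in SL(2,\mathbb R)$, the function $g(M_n)-g(\Lambda_n)$ maps $\mathbb C_+$ into itself. Its boundary argument is $\pi/2$ a.e. on $E$. So its argument at $z$ differs from $\pi/2$ by at most $\frac\pi2\omega(z)$.

For fixed $z$ and $n$, choose $g$ with $g(M_n(z))=i+t$ and $g(\overline{\Lambda_n(z)})=i-t$, where $t\ge0$. Then $g(M_n)-g(\Lambda_n)=2(i+t)$ at $z$, so $\arctan t\le\frac\pi2\omega(z)$. Therefore
$$\frac{|M_n-\overline{\Lambda_n}|}{|M_n-\Lambda_n|}=\rho(i+t,i-t)=\frac t{\sqrt{1+t^2}}\le C\sqrt y. \tag{6.1}$$

Next put $H_n=M_n-\Lambda_n$. The Poisson representation of $\arg H_n-\pi/2$ gives
$$|(\log H_n)'(z)|\le\frac12\int_{\mathbb R\setminus E}\frac{dt}{|t-z|^2}\le Cy^{-1/2}\qquad(z\in\Gamma(x)).$$
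Integrate along the ray from $x$ through $z$, from $z$ up to height $1$, where $|H_n|\asymp1$ uniformly in $n$. It follows that $|H_n(z)|\asymp1$ near $x$, uniformly in $n$.

Now (6.1) gives $|\Lambda_n-\overline{M_n}|\le C\sqrt y$. Since $2i\operatorname{Im}M_n=H_n+\Lambda_n-\overline{M_n}$, we get $\operatorname{Im}M_n\ge c$ near $x$. Then (5.1) gives $|M_n|\le C$.

So almost every $x\in E$ is transparent, and Proposition 5.1 gives $E\subset\Sigma_{ac}(\tilde J)$. The reverse inclusion follows from Weyl's theorem. ∎

## 7. Proof of Theorem D

**Lemma 7.1.** Let $J$ be two-sided and $x\in\mathbb R$. Suppose $J\psi=x\psi$ has a bounded solution with $\psi,\bar\psi$ linearly independent and
$$\Big|\sum_{j=n}^{n+L-1}\psi_j^2\Big|\le C\sqrt L\qquad(n\in\mathbb Z,\ L\ge1). \tag{7.1}$$
Then $x$ is transparent.

*Proof.* Write $[f,g]_n=a_n(f_{n+1}g_n-f_ng_{n+1})$. After scaling and possibly conjugating $\psi$, assume $[\psi,\bar\psi]=-i$. Since $\psi$ is bounded, this gives $|\psi_n|\asymp1$. It also shows that the numbers $a_{n-1}\psi_{n-1}/\psi_n$, whose imaginary parts are $1/(2|\psi_n|^2)$, lie in a compact subset of $\mathbb C_+$.

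Let $z=x+\zeta\in\Gamma(x)$ and $u=u^+(z)$. Write
$$(u_n,u_{n+1})=\alpha_n(\psi_n,\psi_{n+1})+\beta_n(\bar\psi_n,\bar\psi_{n+1}).$$
Green's formula gives
$$|\alpha_n|^2-|\beta_n|^2=i[u,\bar u]_n=2y\sum_{j>n}|u_j|^2>0.$$
So $r_n=\beta_n/\alpha_n$ satisfies $|r_n|<1$.

For $g=\psi$ and $g=\bar\psi$ we have $[u,g]_n-[u,g]_{n-1}=\zeta u_ng_n$. This yields
$$r_{n-1}=\frac{r_n+i\zeta(\psi_n^2+r_n|\psi_n|^2)}{1-i\zeta(|\psi_n|^2+r_n\bar\psi_n^2)}=e^{2i\zeta|\psi_n|^2}r_n+i\zeta(\psi_n^2+r_n^2\bar\psi_n^2)+O(y^2).$$
In particular $|r_n-r_{n-1}|\le Cy$. Put $P_j=\exp(2i\zeta\sum_{n<l<j}|\psi_l|^2)$, so that $|P_j|\le Ce^{-cy(j-n)}$. Iteration gives
$$r_n=i\zeta\sum_{j>n}P_j(\psi_j^2+r_j^2\bar\psi_j^2)+O(y).$$

The increments of both $P_j$ and $P_jr_j^2$ are $O(ye^{-cy(j-n)})$. Summation by parts and (7.1) give
$$|r_n|\le Cy^2\sum_{L\ge1}\sqrt L\,e^{-cyL}+Cy\le C\sqrt y.$$
Hence $M_n(z)=a_{n-1}\psi_{n-1}/\psi_n+O(\sqrt y)$, uniformly in $n$.

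Reflecting the lattice reverses the sign of the Wronskian and so exchanges the roles of $\psi$ and $\bar\psi$. The same argument therefore gives $\Lambda_n(z)=a_{n-1}\bar\psi_{n-1}/\bar\psi_n+O(\sqrt y)$. ∎

Write $e(t)=e^{2\pi it}$, $\mathbb T=\mathbb R/\mathbb Z$ and $\|t\|_{\mathbb T}=\operatorname{dist}(t,\mathbb Z)$. For fixed $\alpha$, almost every $\xi\in\mathbb R$ satisfies, for some $c>0$,
$$\|\xi+k\alpha\|_{\mathbb T}\ge c(1+|k|)^{-2}\quad(k\in\mathbb Z),\qquad\|q\xi\|_{\mathbb T}\ge cq^{-2}\quad(q\ge1). \tag{7.2}$$

**Lemma 7.2.** Let $\alpha$ be irrational. Let $\phi\in C^\infty(\mathbb T,\mathbb R)$ have mean $\xi$ satisfying (7.2), and put $\mathcal Uf=e(\phi)f(\cdot+\alpha)$. Then for every $u\in C^\infty(\mathbb T,\mathbb C)$,
$$\Big\|\sum_{0\le j<L}\mathcal U^ju\Big\|_\infty\le C\sqrt L.$$

*Proof.* We may assume $L$ is large. Put $D=L^{1/32}$.

*Case 1: $\|k\alpha\|_{\mathbb T}\ge D^{-4}$ for $1\le k\le D$.* The real function
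$$h(\theta)=\sum_{0<|k|\le D}\frac{\hat\phi_k\,e(k\theta)}{e(k\alpha)-1}$$
satisfies $\|h\|_{C^4}\le CD^4$ and $\phi=\xi+h(\cdot+\alpha)-h+O(L^{-2})$. With $g=u\,e(h)$, we get
$$\mathcal U^ju=e(-h)\,e(j\xi)\,g(\cdot+j\alpha)+O(1/L)\qquad(j<L).$$
Expand $g$ in a Fourier series and use (7.2). The sum is then bounded by
$$C+C\sum_k|\hat g_k|(1+|k|)^2\le C+C\|g\|_{C^4}\le CD^{16}=C\sqrt L.$$

*Case 2: $q\alpha=p+\beta$ with $1\le q\le D$, $p\in\mathbb Z$ and $|\beta|<D^{-4}$.* Take $q$ minimal, so that $\gcd(p,q)=1$. Since $\alpha$ is irrational, $q$ is large when $L$ is large.

Let $\Delta=\sum_{0\le j<q}\phi(\cdot+j\alpha)$, so that $\mathcal U^qf=e(\Delta)f(\cdot+\beta)$. The corresponding sum with $p/q$ in place of $\alpha$ contains only Fourier modes divisible by $q$. Comparing the two sums gives
$$\|\Delta-q\xi\|_{C^{16}}\le C(q^{-3}+q|\beta|)\le Cq^{-3}.$$
By (7.2), $\|(1-e(\Delta))^{-1}\|_{C^{16}}\le Cq^2$.

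Starting from $u_0=u$, define
$$f_l=\frac{u_l}{1-e(\Delta)},\qquad u_{l+1}=e(\Delta)\big(f_l(\cdot+\beta)-f_l\big).$$
Then $u_l=(1-\mathcal U^q)f_l+u_{l+1}$. By induction, for $l\le16$,
$$\|u_l\|_{C^{16-l}}\le C(q^2|\beta|)^l\le CD^{-2l}.$$
Thus $u=(1-\mathcal U^q)f+u_{16}$, with $\|f\|_\infty\le Cq^2$ and $\|u_{16}\|_\infty\le C/L$. Since $\mathcal U$ is an isometry in the supremum norm, telescoping bounds the sum by $Cq^3+C\le C\sqrt L$. ∎

**Proof of Theorem D.** Let $Z$ be the set of energies $x$ at which the cocycle
$$S_x(\theta)=\begin{pmatrix}x-w(\theta)&-1\\1&0\end{pmatrix}$$
over rotation by $\alpha$ has zero Lyapunov exponent. Let $\operatorname{rot}(x)$ be its fibered rotation number. We use two facts from Avila–Fayad–Krikorian [AFK, Theorem 1.2 and Lemmas 1.4, 1.5]. Both hold for every irrational $\alpha$.

1. For a.e. $x\in Z$ there is an analytic $B:\mathbb T\to SL(2,\mathbb R)$ such that $B(\cdot+\alpha)^{-1}S_xB$ takes values in $SO(2)$.
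2. If $\mathcal P\subset\mathbb T$ has full measure, then $\operatorname{rot}(x)\in\mathcal P$ for a.e. $x\in Z$.

Since $S_x$ is homotopic to a constant, the rotation in the first fact has angle $2\pi\varphi$ for an analytic $\varphi:\mathbb T\to\mathbb R$. The mean of $\varphi$ lies in $\operatorname{rot}(x)+\alpha\mathbb Z+\mathbb Z$. The set of $r\in\mathbb T$ such that $2r+2d\alpha$ satisfies (7.2) for every $d\in\mathbb Z$ has full measure. So, by the second fact, the mean of $2\varphi$ satisfies (7.2) for a.e. $x\in Z$.

Fix such an $x$. Let $b(\cdot)$ be the first component of $B(\cdot)(1,-i)^T$. Let $\psi$ solve $H_W\psi=x\psi$ with $(\psi_0,\psi_{-1})^T=B(\theta)(1,-i)^T$. Then $\psi$ and $\bar\psi$ are linearly independent, and
$$\psi_n=c_n\,b(\theta+n\alpha),\qquad c_0=1,\qquad c_{n+1}=e(\varphi(\theta+n\alpha))\,c_n.$$
In particular $\psi$ is bounded. With $\mathcal U$ built from $\phi=2\varphi$, we have
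$$\psi_{n+j}^2=c_n^2\,(\mathcal U^jb^2)(\theta+n\alpha).$$
Lemma 7.2 gives (7.1), so $x$ is transparent by Lemma 7.1. Proposition 5.1 now gives $Z\subset\Sigma_{ac}(\tilde J)$.

Conversely, for every phase $\theta'$, the operator $H_{w(\theta'+\cdot\,\alpha)}$ is a right limit of $\tilde J$. By [LS, Re], $\Sigma_{ac}(\tilde J)$ is contained in the essential support of the a.c. spectrum of each right limit. For a.e. $\theta'$ that support lies in $Z$, by the Ishii–Pastur theorem.

Hence $\Sigma_{ac}(\tilde J)=Z$ for every Hilbert–Schmidt Jacobi perturbation $\tilde J$ of $H_W^+$, including $H_W^+$ itself. ∎

## References

[AFK] A. Avila, B. Fayad, R. Krikorian, *A KAM scheme for SL(2,ℝ) cocycles with Liouvillean frequencies*, Geom. Funct. Anal. 21 (2011); arXiv:1001.2878.

[ALS] A. Avila, Y. Last, B. Simon, *Bulk universality and clock spacing of zeros for ergodic Jacobi matrices with absolutely continuous spectrum*, Anal. PDE 3 (2010).

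[AS] J. Avron, B. Simon, *Almost periodic Schrödinger operators I. Limit periodic potentials*, Comm. Math. Phys. 82 (1981).

[Av] A. Avila, *On the Kotani–Last and Schrödinger conjectures*, J. Amer. Math. Soc. 28 (2015).

[BL] J. Breuer, Y. Last, *Stability of spectral types for Jacobi matrices under decaying random perturbations*, J. Funct. Anal. 245 (2007).

[BP] S. Breimesser, D. Pearson, *Asymptotic value distribution for solutions of the Schrödinger equation*, Math. Phys. Anal. Geom. 3 (2000).

[CK] M. Christ, A. Kiselev, *Absolutely continuous spectrum for one-dimensional Schrödinger operators with slowly decaying potentials: some optimal results*, J. Amer. Math. Soc. 11 (1998).

[DHKS] D. Damanik, D. Hundertmark, R. Killip, B. Simon, *Variational estimates for discrete Schrödinger operators with potentials of indefinite sign*, Comm. Math. Phys. 238 (2003).

[DK] P. Deift, R. Killip, *On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials*, Comm. Math. Phys. 203 (1999).

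[DKS] D. Damanik, R. Killip, B. Simon, *Perturbations of orthogonal polynomials with periodic recursion coefficients*, Ann. of Math. 171 (2010).

[DLYZ] D. Damanik, X. Li, J. You, Q. Zhou, *Stability of spectral types of quasi-periodic Schrödinger operators with respect to perturbations by decaying potentials*, arXiv:2212.03113.

[GM] J. Garnett, D. Marshall, *Harmonic Measure*, Cambridge University Press, 2005.

[Ki] R. Killip, *Perturbations of one-dimensional Schrödinger operators preserving the absolutely continuous spectrum*, Int. Math. Res. Not. (2002).

[KLS] A. Kiselev, Y. Last, B. Simon, *Stability of singular spectral types under decaying perturbations*, J. Funct. Anal. 198 (2003).

[Ko1] R. Kozhan, *Meromorphic continuations of finite gap Herglotz functions and periodic Jacobi matrices*, arXiv:1210.4627.

[Ko2] R. Kozhan, *Finite range perturbations of finite gap Jacobi and CMV operators*, arXiv:1410.7272.

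[KS] R. Killip, B. Simon, *Sum rules for Jacobi matrices and their applications to spectral theory*, Ann. of Math. 158 (2003).

[La] Y. Last, *Destruction of absolutely continuous spectrum by perturbation potentials of bounded variation*, Comm. Math. Phys. 274 (2007).

[LL] Y. Last, M. Lukic, *ℓ² bounded variation and absolutely continuous spectrum of Jacobi matrices*, Comm. Math. Phys. 359 (2018).

[LS] Y. Last, B. Simon, *Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators*, Invent. Math. 135 (1999).

[MNT] A. Máté, P. Nevai, V. Totik, *Szegő's extremum problem on the unit circle*, Ann. of Math. 134 (1991).

[Ra] E. Rakhmanov, *Equilibrium measure and the distribution of zeros of the extremal polynomials of a discrete variable*, Sb. Math. 187 (1996).

[Re] C. Remling, *The absolutely continuous spectrum of Jacobi matrices*, Ann. of Math. 174 (2011).

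[Si] B. Simon, *Szegő's Theorem and Its Descendants*, Princeton University Press, 2011.

[SY] M. Sodin, P. Yuditskii, *Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions*, J. Geom. Anal. 7 (1997).

[Yu] P. Yuditskii, *Killip–Simon problem and Jacobi flow on GMP matrices*, Adv. Math. 323 (2018).
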